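\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\ba}[1]{\bar{#1}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Classification of cores]{The classification of cores of tent map inverse limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37B45, 37E05, 54F15, 03E15}
\keywords{inverse limit, tent map, Core Ingram Conjecture, folding point, Borel reducibility}

\begin{abstract}
We show that the homeomorphism problem for cores of tent map inverse limits is Borel bireducible with the isomorphism problem for countable graphs. One direction attaches a complete invariant to every core. The other shows that no simpler kind of invariant exists, on any interval of slopes. In particular the Core Ingram Conjecture fails.
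\end{abstract}

\maketitle

\section{Introduction}

For $\sqrt2<s\le2$ let $T_s(x)=\min\{sx,s(1-x)\}$, and put $c=1/2$ and $c_n=T_s^n(c)$. The inverse limit of $T_s$ on $[0,1]$ is the union of a ray and an indecomposable continuum, the \emph{core}
$$X_s=\varprojlim\{[c_2,c_1],T_s\}.$$
Much of the work on these spaces has been aimed at their topological classification. Ingram conjectured that the inverse limit on $[0,1]$ determines $s$. This was proved for periodic critical points by Kailhofer \cite{Ka} (see also \cite{BJKK}), for finite critical orbits by \v Stimac \cite{St}, for non-recurrent critical points by Raines and \v Stimac \cite{RS}, and for all slopes by Barge, Bruin and \v Stimac \cite{BBS}. Moreover each self-homeomorphism of that space is isotopic to a power of the shift. This is due to Block, Jakimovik, Kailhofer and Keesling \cite{BJKK} in the periodic case, to Block, Keesling, Raines and \v Stimac \cite{BKRS} in the non-recurrent case, and to Bruin and \v Stimac \cite{BS1} in general.

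The general proofs are anchored at the endpoint of the ray. The attractor, however, is the core, and the classification of cores has remained open. The expected answer was the following.
\begin{center}\textbf{Core Ingram Conjecture:}\end{center}
\begin{quote}
If $s\ne t$, then $X_s$ and $X_t$ are not homeomorphic.
\end{quote}
It is known for finite critical orbits \cite{Ka,St}, for Fibonacci-like maps by Bruin and \v Stimac \cite{BS2}, and for non-recurrent critical points by Anu\v si\'c, Bruin and \v Cin\v c \cite{ABC}.

We determine exactly what kind of invariant classifies the cores. Graphs with vertex set $\N$ form a Polish space, so it makes sense to speak of Borel maps between slopes and graphs.
\begin{quote}
\textbf{Main Theorem:}
(A) There is a Borel map $s\mapsto G_s$ from $(\sqrt2,2]$ to countable graphs such that $X_s$ and $X_t$ are homeomorphic if and only if $G_s$ and $G_t$ are isomorphic.

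(B) For every nondegenerate interval $S\subseteq(\sqrt2,2]$ there is a Borel map $G\mapsto s(G)$ from countable graphs to $S$ such that $G$ and $G'$ are isomorphic if and only if $X_{s(G)}$ and $X_{s(G')}$ are homeomorphic.
\end{quote}
Part (A) covers all slopes, including those with a dense critical orbit. It is special to these spaces, since continua in general admit no such classification \cite{CG,Hj}. Part (B) says that the cores are as hard to classify as any class of countable structures. The nearest result of this type that we know is the theorem of Bruin and Vejnar \cite{BV}, that conjugacy of interval maps has the same complexity.

Part (A) is proved in Section 3. The main difficulty is a dense critical orbit, when every point is a folding point. We show that either the laps of the iterates of $T_s$ can end anywhere, and all such slopes give the same continuum, or else $X_s$ is the image of a topologically defined compact space whose components map to points. Part (B) occupies Sections 4--6. There we write a countable linear order into the way folding points of nearby arcs accumulate on an arc.

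Several ideas are borrowed. Generic sequences of chains come from the projective Fra\"\i ss\'e theory of Irwin and Solecki \cite{IS}. Steering the critical orbit so that a short interval is folded in a prescribed way goes back to Barge, Brucks and Diamond \cite{BBD}. Sliding cross-sections along arcs is the argument of Parry and Sullivan \cite{PS}. Coding linear orders by closed subsets of the line is standard; see \cite{Hj}.

\section{Definitions and Preliminary Lemmas}

Let $T$ be the restriction of $T_s$ to $I=[c_2,c_1]$, and let $r>c$ be its fixed point. Points of $X_s$ are sequences $\ba x=(x_0,x_1,\dots)$ with $T(x_{n+1})=x_n$, and $\pi_n(\ba x)=x_n$. A \emph{lap} of $T^n$ is a maximal interval on which $T^n$ is monotone. Itineraries use $0$ on the left of $c$ and $1$ on the right.

We use the following standard facts \cite{BB}. Every subinterval of $I$ is mapped onto $I$ by some iterate, so $\w(c)$ is either $I$ or nowhere dense. The kneading sequence increases strictly with $s$. A sequence whose shifts all lie strictly between the itineraries of $c_2$ and $c_1$ is the itinerary of a unique point.

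Let $F$ be the set of \emph{folding points}, those with no neighborhood homeomorphic to the product of a Cantor set and an open arc. By a theorem of Raines \cite[Theorem 2.2]{Ra} (see \cite[Section 4]{AABC} for the core),
\begin{equation}\label{raines}
\ba x\in F\iff x_n\in\w(c)\text{ for all }n.
\end{equation}

The first lemma excludes zigzags; compare \cite[Lemma 1]{ABC}.

\begin{lemma}\label{zigzag}
If $T^n$ maps $(a,b)$ into the open interval between $T^n(a)$ and $T^n(b)$, then $T^n$ is injective on $[a,b]$.
\end{lemma}

\begin{proof}
Otherwise let $j<n$ be least such that $c$ is interior to $T^j[a,b]$. An endpoint of this interval that is nearest to $c$ has the same image as another of its points. This contradicts the hypothesis.
\end{proof}

A \emph{chain} is a finite linearly ordered set with at least two elements, called \emph{links}. A \emph{cut} is a pair of adjacent links. Suppose that $\varphi:L\to K$ sends adjacent links to equal or adjacent links. The \emph{word} of $\varphi$ is the list of its values with immediate repetitions deleted. A \emph{turn} is a letter whose two neighbors are equal. A \emph{right unfolding} replaces $w_1\dots w_k$ by $w_1\dots w_kw_{k-1}\dots w_j$ for some $j<k$, and left unfoldings are defined symmetrically. A word is \emph{straight} if it lists all of $K$ in increasing or decreasing order. We call $\varphi$ a \emph{folding map} if its word arises from a straight word by unfoldings.

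Applying $\varphi$ to an unfolding of a word in $L$ gives an unfolding of the image word, or the image word itself. Hence a composition $\varphi\psi$ of folding maps is a folding map, and each of its turns is a turn of $\varphi$ or the image of a turn of $\psi$.

Let $B$ be an interval of $K$ containing neither end link. A \emph{crossing} of $B$ is a maximal interval of $\varphi^{-1}(B)$ whose two neighbors are mapped to opposite sides of $B$. The crossings of $B$ under $\varphi\psi$ are exactly the $\psi$-crossings of its $\varphi$-crossings.

Call a word \emph{one-sided} if it arises from a straight word by right unfoldings alone. A bar over a word denotes its reverse.

\begin{lemma}\label{onesided}
Let $w=\xi\lambda\eta$ be the word of a folding map, with $\lambda$ straight. Let $w^\sharp$ be the word read from the beginning of $\lambda$ to the end of $w$ and then back to the beginning of $w$. Then $\lambda\eta$, $\bar\lambda\bar\xi$ and $w^\sharp$ are one-sided.
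\end{lemma}

\begin{proof}
If the first two words are one-sided, then so is $w^\sharp$: unfold $\lambda\eta$ completely, so that it ends in $\bar\lambda$, and continue as in $\bar\lambda\bar\xi$. Note also that an initial part of a one-sided word is one-sided if it contains the initial straight word.

We use induction on the number of unfoldings. By symmetry let $w'$ be a right unfolding of $w$. A straight subword $\lambda'$ of $w'$ has no turn in its interior, so it lies in $w$ or is the mirror image of a straight subword of $w$. In the first case, reading $w'$ leftwards through $\lambda'$ gives the same word as in $w$, and reading rightwards gives an initial part of $w^\sharp$. In the second case $\lambda'$ mirrors some $\lambda$, where $w=\xi\lambda\eta$. Reading rightwards then gives an initial part of $\bar\lambda\bar\xi$, and reading leftwards gives $w^\sharp$.
\end{proof}

A \emph{partition} is a finite nonempty set $P\subset I\setminus\{c_1,c_2,\dots\}$. We identify it with the chain of closed intervals into which it divides $I$, and write $|J|$ for the union of a set $J$ of links. If $P'\supseteq T^{-n}(P)$, then $T^n$ induces a map $[T^n]:P'\to P$. It is a folding map, because $T$ induces at most one unfolding from $T^{-j-1}(P)$ to $T^{-j}(P)$. Each of its turns contains some $c_k$. By Lemma \ref{zigzag}, its crossings of $B$ correspond to the intervals that $T^n$ maps homeomorphically onto $|B|$.

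A \emph{presentation} of $X_s$ consists of partitions $P_i$ and integers $n_0<n_1<\cdots$ such that the maps $\rho_{ij}=[T^{n_j-n_i}]:P_j\to P_i$ are defined for $i<j$, and
$$\delta_i=\max_{v\in P_i}\operatorname{diam}\pi_{n_i}^{-1}(v)\to0.$$
A \emph{thread} is a point $(v_i)$ of the inverse limit of these chains. It determines the unique point $\ba x$ with $x_{n_i}\in v_i$ for all $i$. Thus $X_s$ is the quotient of the space of threads in which two threads are identified if their terms are always equal or adjacent.

Suppose that the $P_i$ and $\rho_{ij}$ belong to a category whose objects are chains, possibly with additional structure, and whose morphisms are folding maps. The presentation is \emph{generic} if for every morphism $\varphi:L\to P_i$ there are $j>i$ and a morphism $\psi:P_j\to L$ with $\varphi\psi=\rho_{ij}$.

\begin{lemma}\label{unique}
If $X_s$ and $X_t$ have presentations that are generic in the same category and have isomorphic first terms, then $X_s$ and $X_t$ are homeomorphic.
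\end{lemma}

\begin{proof}
Start with the isomorphism and apply genericity alternately on the two sides. This gives morphisms $P_0\leftarrow P'_0\leftarrow P_{i_1}\leftarrow P'_{j_1}\leftarrow P_{i_2}\leftarrow\cdots$ in which any two consecutive arrows compose to a bonding map. They induce a homeomorphism between the spaces of threads that respects the identifications in both directions.
\end{proof}

We next explain how the maps $\psi$ will be found. Let $P$ be a partition and $\varphi:L\to P$ a folding map. Reversing $L$ if necessary, choose an interval $L'\subseteq L$ on which $\varphi$ is nondecreasing and onto. Identify $L'$ with a partition $\tilde P\supseteq P$ so that $\varphi|_{L'}$ is induced by inclusion. The \emph{tour} of $L$ ascends from the first link of $L'$ to the last link $\ell$ of $L$, and then descends to the first link of $L$. Its image under $\varphi$ has the one-sided word $w^\sharp$ of Lemma \ref{onesided}.

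Let $A=[c_2,z]$. The set $T^{-n}(P)$ divides $A$ into \emph{segments}, each mapped into a link of $P$. The list of these links, read from $z$ to $c_2$, is the \emph{word of $T^n$ on $A$}. We say that $(A,n)$ \emph{imitates} $\varphi$ if this word is $w^\sharp$, the point $T^n(z)$ is off the critical orbit, and the first monotone piece, starting at $z$, runs from the first link of $\tilde P$ to the last. In that case we can subdivide $A$ into consecutive intervals, one for each term $u$ of the tour, so that $T^n$ maps the interval of $u$ into $\varphi(u)$.

\begin{lemma}\label{retract}
Let $(A,n)$ imitate $\varphi$, and let $P'$ be a partition containing $z$, the subdivision points and $T^{-n}(\tilde P)$. Define $\psi:P'\to L$ by the tour on $A$, and by $[T^n]:P'\to\tilde P=L'$ on $[z,c_1]$. Then $\psi$ is a folding map and $\varphi\psi=[T^n]$. Each turn of $\psi$ is $\ell$ or a link of $\tilde P$ containing some $c_k$.
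\end{lemma}

\begin{proof}
Read from left to right. On $A$ the word of $\psi$ is one unfolding of a straight word, and it ends by descending through $L'$. The word of $[T^n]:P'\to\tilde P$ also descends through $L'$ just before $z$. By Lemma \ref{onesided}, its remainder is produced from that descent by right unfoldings. The same unfoldings produce the remainder of the word of $\psi$.
\end{proof}

Imitating intervals are built by repeating the following \emph{unfolding step}. Let $A=[c_2,z]$ be short and let $y$ be interior to one of its segments other than the last. Take $\hat y<c<\hat z$ near $c$ with $T^2(\hat y)=y$ and $T^2(\hat z)=z$. Suppose that $T^k$ maps $A'=[c_2,z']$ homeomorphically onto $[\hat y,\hat z]$, with $T^k(c_2)=\hat y$. Then the word of $T^{k+2+n}$ on $A'$ is the right unfolding of the word of $T^n$ on $A$ that goes back to the segment containing $y$.

\section{Complete Invariants}

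The invariants will be countable rooted trees with labelled nodes. Such trees can be coded by graphs in a Borel way \cite{FS}.

\begin{lemma}\label{tree}
Let $S$ be a Borel set of slopes. Suppose that for each $s\in S$ we are given, in a Borel way, a countable family of closed subsets of $X_s$ and a nonempty set of \emph{admissible} finite sequences from this family, closed under initial segments. Assume the following.
\begin{enumerate}
\item Every admissible sequence has admissible extensions containing covers of $X_s$ of arbitrarily small mesh.
\item Suppose that a homeomorphism $X_s\to X_t$ carries an admissible sequence $\alpha$ to an admissible sequence $\beta$. Then every admissible one-term extension of $\alpha$ is carried by some homeomorphism to an admissible extension of $\beta$.
\end{enumerate}
Then there is a Borel assignment of labelled trees $\C T_s$, $s\in S$, such that $X_s$ and $X_t$ are homeomorphic if and only if $\C T_s\cong\C T_t$.
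\end{lemma}

\begin{proof}
Take the tree of admissible sequences and repeat every child of every node countably many times. Label the node $(A_1,\dots,A_n)$ by recording which subfamilies have a common point and which cover $X_s$.

Let $X_s$ and $X_t$ be homeomorphic. Call two nodes related if a homeomorphism carries one sequence to the other. The roots are related, and related nodes have the same label. By (2), each child of one of two related nodes is related to infinitely many children of the other. So their children can be matched bijectively in related pairs, and we obtain an isomorphism level by level.

Conversely, let the trees be isomorphic. Using (1) alternately on the two sides, we find corresponding branches $(A_i)$ and $(B_i)$ that both contain finite covers of arbitrarily small mesh. For $\ba x\in X_s$, the sets $B_i$ with $\ba x\in A_i$ have a common point. They include a member of each finite cover of $X_t$ in the branch, so this point $h(\ba x)$ is unique. Given such a cover, every point near $\ba x$ lies in one of the corresponding sets $A_i$ that also contains $\ba x$. Hence $h$ is continuous. The map defined symmetrically is its inverse.
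\end{proof}

\begin{lemma}\label{thin}
Lemma \ref{tree} applies to the set of slopes with $\w(c)\neq I$.
\end{lemma}

\begin{proof}
Let $Y$ be the closure of $\{c_1,c_2,\dots\}$, a nowhere dense set. Let $Q$ consist of the rational points of $I\setminus Y$ and all their iterated preimages. Call $\pi_n^{-1}(W)$ \emph{standard} if $W$ is a union of links of a partition contained in $Q$. A sequence of standard sets is admissible if their boundaries are pairwise disjoint. These data are Borel in $s$, and (1) is clear.

If an open interval $J$ misses $Y$, then $\pi_n^{-1}(J)$ is the product of a zero-dimensional compact set and $J$, with $\pi_n$ as second coordinate. So the boundary $\Sigma$ of a standard set misses $F$ and has an open collar $\Sigma\times(-1,1)$, in which the set is $\Sigma\times[0,1)$.

To check (2), let $A\subseteq X_t$ be the image of the new term under the given homeomorphism, and let $\Sigma$ be its boundary. Take a collar of $\Sigma$ that misses the boundaries of the terms of $\beta$. Each point of $\Sigma$ has a coordinate outside $Y$. Indeed, by \eqref{raines} its coordinates are eventually outside $\w(c)$, and if infinitely many were on the critical orbit then they would be periodic.

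We can therefore split $\Sigma$ into finitely many clopen pieces $\Sigma'$, and find for each of them $n$, $\eps>0$, an interval $J$ missing $Y$ and a rational $y$, with the following property. Every arc $\{\sigma\}\times[-\eps,\eps]$, $\sigma\in\Sigma'$, is mapped by $\pi_n$ into $J$, hence injectively, and has $y$ in the interior of its image. Slide along these arcs so as to move $\Sigma'$ onto
$$\pi_n^{-1}(y)\cap(\Sigma'\times(-\eps,\eps)).$$
The resulting homeomorphism preserves the terms of $\beta$. The displayed set is clopen in $\pi_n^{-1}(y)$, so it is determined by one later coordinate. Hence we may assume that $\Sigma=\pi_n^{-1}(E)$ for some $n$ and a finite set $E\subset Q$.

It remains to see that $A$ is now standard. Let $E'$ be a union of small open intervals about the points of $E$. The complement of $\pi_n^{-1}(E')$ is the disjoint union of two compact sets, its parts inside and outside $A$. For large $N$ their images under $\pi_N$ are disjoint. The union of these images meets each link of $T^{n-N}(E)$ in an interval, which must lie in just one image. Each point of $\pi_n^{-1}(E')\setminus\Sigma$ is joined to the complement by an arc missing $\Sigma$. It follows that $A$ is the preimage under $\pi_N$ of a union of links.
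\end{proof}

Call $s$ \emph{free} if for every interior point $e$ of $I$ and every open interval $V\subset I$ there are $n$ and $z$ such that $T^n$ is injective on $[c_2,z]$, $T^n(z)=e$ and $T^n(c_2)\in V$. By shrinking $V$ we can make $n$ arbitrarily large, and hence $z$ arbitrarily close to $c_2$.

\begin{lemma}\label{free}
If $s$ and $t$ are free, then $X_s$ and $X_t$ are homeomorphic.
\end{lemma}

\begin{proof}
Use the category of all chains and folding maps. Let $\varphi:L\to P$ be given, and choose $L'$ and $\tilde P$ as in Section 2. Freeness gives a short interval $[c_2,z]$ that some iterate maps monotonically from the first link of $\tilde P$ to the last. It also allows us to carry out any unfolding step, since $\hat y$ may be chosen anywhere in an open interval. As $w^\sharp$ is one-sided, we obtain a pair $(A,n)$ imitating $\varphi$, with $n$ as large as we like. Lemma \ref{retract} then gives $\psi:P'\to L$ with $\varphi\psi=[T^n]$ for every partition $P'$ containing a certain finite set.

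There are only countably many folding maps into each chain. Treating them all in turn, we build a generic presentation that starts with two links. Now apply Lemma \ref{unique}.
\end{proof}

\begin{lemma}\label{blocked}
If $s$ is not free, then every open interval in $I$ contains points $a<a'<b'<b$ with the following property. No lap of an iterate of $T$ has an image $[y,y']$ with $y\le a$ and $y'\in(b',b)$, or with $y\in(a,a')$ and $y'\ge b$.
\end{lemma}

\begin{proof}
Call a pair $(e,V)$ \emph{blocked} if no lap has an image that contains $e$ and has an endpoint in $V$. Take $e$ and $V$ for which freeness fails, and shrink $V$ so that its closure misses $e$, $c_1$ and $c_2$. Then $(e,V)$ is blocked. Indeed, if an endpoint of a lap of $T^n$ is mapped into $V$, then it is mapped to $c_2$ by some $T^i$ with $i\le n$. On this lap $T^n$ therefore factors through an interval $[c_2,z]$.

If $g$ is a branch of $T^{-j}$ defined on all of $I$, then $(g(e),g(V))$ is blocked too. By Lemma \ref{zigzag}, every open interval contains $g(I)$ for such a branch. Composing with the inverse of $T|_{[c,c_1]}$ shows that both orientations occur. Choose branches with $g_1(I)$ to the left of $g_2(I)$, with $g_1(V)$ to the left of $g_1(e)$, and with $g_2(V)$ to the right of $g_2(e)$. Put $(a,a')=g_1(V)$ and $(b',b)=g_2(V)$.
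\end{proof}

Now let $\w(c)=I$. A point $\ba x$ is an \emph{endpoint} of $X_s$ if the family $\C O(\ba x)$ of subcontinua containing it is linearly ordered by inclusion. This family is then an arc from $\{\ba x\}$ to $X_s$ in the hyperspace of subcontinua. When $\w(c)=I$, the endpoints are dense in $X_s$ \cite[Section 4.2]{AABC}. Let
$$\Omega_s=\overline{\{\C O(\ba x):\ba x\text{ is an endpoint of }X_s\}},$$
where the closure is taken in the space of compact families of subcontinua. Every element of $\Omega_s$ is linearly ordered by inclusion and contains exactly one singleton. This defines a continuous surjection $\kappa:\Omega_s\to X_s$. Both $\Omega_s$ and $\kappa$ are defined by the topology of $X_s$ alone.

\begin{lemma}\label{omega}
If $\w(c)=I$ and $s$ is not free, then the sets $\kappa(U)$, with $U$ clopen in $\Omega_s$, include finite covers of $X_s$ of arbitrarily small mesh.
\end{lemma}

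\begin{proof}
Fix $k$, and fix $a<a'<b'<b$ as in Lemma \ref{blocked}. Call a subcontinuum $C$ \emph{left} if $\min\pi_k(C)\le a$ and $\max\pi_k(C)\le b'$. Call it \emph{right} if $\max\pi_k(C)\ge b$ and $\min\pi_k(C)\ge a'$. Let $\Omega^-$ and $\Omega^+$ be the sets of elements of $\Omega_s$ that contain a left, respectively a right, subcontinuum. These sets are closed. They are disjoint, because a left and a right subcontinuum are never nested.

We claim that they cover $\Omega_s$. It is enough to show that each endpoint $\ba x$ lies in a left or a right subcontinuum. If $x_k\notin(a,b)$, then $\{\ba x\}$ will do. Otherwise let $U_n$ be the component of $x_{k+n}$ in $T^{-n}(a,b)$. If every $U_n$ had one endpoint over $a$ and the other over $b$, then Lemma \ref{zigzag} would make $\ba x$ an interior point of an arc. So some $U_n$ has, say, an endpoint over $a$ and none over $b$.

The maximum $y'<b$ of $T^n$ on $\overline{U_n}$ is attained at an endpoint of a lap. By Lemma \ref{zigzag}, $T^n$ is monotone from the endpoint over $a$ to the nearest point where this maximum is attained. Hence $y'\le b'$, by Lemma \ref{blocked}. The closure of the component of $\ba x$ in $\pi_k^{-1}(a,b)$ reaches the boundary of that open set, and $\pi_k$ maps it into $[a,y']$. It is therefore a left subcontinuum. This proves the claim.

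We have $\pi_k\kappa\le b'$ on $\Omega^-$ and $\pi_k\kappa\ge a'$ on $\Omega^+$. Since the four points can be taken in any open interval, $\pi_k\kappa$ is constant on each component of $\Omega_s$. This holds for all $k$, so $\kappa$ is constant on components. Each component of a compact metric space has arbitrarily close clopen neighborhoods, and the lemma follows.
\end{proof}

\begin{theorem}\label{partA}
Part (A) of the Main Theorem holds.
\end{theorem}

\begin{proof}
We first check that $\Omega_s$ is a Borel function of $s$ where $\w(c)=I$. Consider the pairs $(s,\ba x)$ such that $\ba x$ lies in two subcontinua of $X_s$, each having a point at distance at least $1/n$ from the other. They form a closed set, whose sections at these slopes are nowhere dense in $X_s$. Run the proof of Baire's theorem, always choosing the first available basic open set. This gives a dense sequence of endpoints that depends on $s$ in a Borel way. The map $\ba x\mapsto\C O(\ba x)$ is continuous on the set of endpoints, because a limit of such arcs is a connected subset of $\C O(\ba x)$ containing both of its ends. So $\Omega_s$ is the closure of the corresponding sequence of arcs. Its clopen subsets are among its intersections with finite unions of basic open sets, and they too can be listed in a Borel way.

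Divide the slopes into three Borel classes. The first consists of those with $F\ne X_s$, that is, with $\w(c)\ne I$. The second consists of those with $F=X_s$ for which the conclusion of Lemma \ref{omega} holds. The third is the rest. The class of $s$ depends only on the topology of $X_s$.

Lemma \ref{thin} gives trees for the first class. For the second, apply Lemma \ref{tree} to the sets $\kappa(U)$, with all finite sequences admissible. Condition (2) holds because every homeomorphism preserves this family. Slopes in the third class are free by Lemma \ref{omega}, so their cores are all homeomorphic by Lemma \ref{free}, and we give them a one-point tree. Finally, record the class in the label of the root.
\end{proof}

\section{Patterns}

We turn to part (B). Fix a compact, totally disconnected set $Z\subset\mathbb R$ whose least and greatest points are not isolated.

A \emph{pattern} is a chain with the following additional structure. Some links are \emph{marked}, including the two end links. Some intervals containing neither end link are \emph{blocks}. Each block $B$ has a sign $\eps_B$ and a locally constant map $\beta_B:Z\to B$ with marked values, nondecreasing if $\eps_B=+$ and nonincreasing if $\eps_B=-$. The set $\beta_B(Z)$ is the \emph{skeleton} of $B$. A cut is marked if both of its links are. We require:
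\begin{itemize}
\item[(P1)] The two cuts bounding a block are marked, and neither bounds another block.
\item[(P2)] If two distinct blocks meet, then one is contained in the other and misses its skeleton.
\end{itemize}

A \emph{morphism} of patterns is a folding map $\varphi:L\to K$ such that:
\begin{itemize}
\item[(M1)] Its turns, and the images of marked links, are marked.
\item[(M2)] If a crossing $J$ of a block $B$ contains a marked link, then $J$ is a block, $\varphi\beta_J=\beta_B$, and $\eps_J=\pm\eps_B$ according as $J$ crosses upwards or downwards.
\item[(M3)] It has a section.
\end{itemize}
To define a section, let $L'\subseteq L$ be an interval that $\varphi$ maps monotonically onto $K$. Call a link of $L'$ \emph{usable} if it is marked and every block that contains it and lies in $L'$ is a crossing of a block of $K$. Then $L'$ is a \emph{section} if there is a usable link over every marked link of $K$, and every cut of $L'$ that is mapped onto a marked cut consists of usable links.

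Informally, marked links are the places where folding may still occur. Condition (M2) says that a passage through a block either loses all of its marks or keeps the whole skeleton.

\begin{lemma}\label{category}
Patterns and morphisms form a category $\C C(Z)$. Up to isomorphism it has countably many objects, and it depends only on the order type of $Z$.
\end{lemma}

\begin{proof}
Let $\psi:M\to L$ and $\varphi:L\to K$ be morphisms with sections $M'$ and $L'$. Conditions (M1) and (M2) for $\varphi\psi$ follow from the descriptions of turns and crossings in Section 2. Put $M''=M'\cap\psi^{-1}(L')$. Let $u\in M''$ be usable for $\psi$, with $\psi(u)$ usable for $\varphi$. A block in $M''$ containing $u$ is a crossing of a block in $L'$ containing $\psi(u)$, hence a crossing of a block of $K$. So $u$ is usable for $\varphi\psi$, and it follows that $M''$ is a section. For the last statement, note that $\beta_B$ is determined by finitely many jumps of $Z$, that is, pairs of consecutive points, together with finitely many links.
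\end{proof}

We will need the following morphisms. Let $a<b$ be marked links of $K$, and let $N$ be a set of marked links with least element $a$ and greatest element $b$. Suppose that whenever a block lying strictly between $a$ and $b$ meets $N$, its skeleton and its bounding cuts lie in $N$. The \emph{test morphism} $L\to K$ consists of three runs. It ascends through $K$, descends to $a$, and ascends to $b$. The first run is a copy of the pattern $K$ and serves as the section. In the second run only the last link is marked. In the third run we mark the links over $N$, and copy the blocks that lie strictly between $a$ and $b$ and meet $N$. The axioms are immediate.

\section{Realizing Patterns}

In this section we construct a slope in a given interval $S$ whose core has a generic presentation in $\C C(Z)$.

Shrink $S$ so that all of its kneading sequences begin with the same word $101^{2k}0$, and fix an odd number $M>2k$. Let $\Gamma^+\subset I$ be the set of points whose itineraries have at least $M$ ones between any two zeros. Let $\Gamma\subset\Gamma^+$ correspond to the shifts of the infinite concatenations of $01^M$ and $01^{M+1}$. All these itineraries occur for all $s\in S$. Both sets are invariant Cantor sets of finite type that miss $c$, $c_1$ and $c_2$, and $r\in\Gamma^+\setminus\Gamma$. Put $\Gamma_m=T^{-m}(\Gamma)$.

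A slope is \emph{settled} if $c$ is eventually mapped to $r$. For such a slope the critical orbit misses every $\Gamma_m$. A point is \emph{settled} if it is eventually mapped to $r$ and its orbit misses $c_2$. It is \emph{tame} if its itinerary ends in $(01^M)^\infty$. A point of $\Gamma_m$ is \emph{regular} if it is a limit of $\Gamma_m$ from both sides. This does not depend on $m$, since $\Gamma$ is of finite type. Tame points are dense in $I$, and they are regular because $M$ is odd. A regular point is also a two-sided limit of settled points of $T^{-m}(\Gamma^+)$. Under a small change of a settled slope, settled points and the points of a given $\Gamma_m$ keep their itineraries and move continuously. We use the same names for their continuations.

All but countably many points of $\Gamma$ are regular and not tame. Fix a Cantor set $\Gamma^*$ of such points whose itineraries begin with $0$, and assume from now on that $Z\subseteq\Gamma^*$. A \emph{copy} of $Z$ is obtained by prefixing one word to all of its itineraries. Every nonempty open subset of $\Gamma_m$ contains tame points, regular non-tame points with eventually periodic itineraries, and copies of $Z$ of both orientations. The orientation is changed by inserting $01^M$.

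\begin{lemma}\label{steer}
Settled slopes are dense in $S$. Let $s$ be settled, let $y\neq r$ be a settled point, and let $e$ be tame. Then there are settled slopes arbitrarily close to $s$ for which some $T^n$ maps an interval $[c_2,z]$ homeomorphically onto the interval between $y$ and $e$, with $T^n(c_2)=y$. We can take $n$ arbitrarily large. We can also arrange that each $T^j[c_2,z]$, $j<n$, either lies in $[c,c_1]$ or is arbitrarily close to the point $c_{j+2}$ of the slope $s$.
\end{lemma}

\begin{proof}
In any interval there are slopes $s'<s''$ for which some $c_j$ lies on different sides of $c$. At $s'$ choose an iterated preimage of $r$ between $c_j$ and $c$. If no slope in $[s',s'']$ were settled, this preimage could be continued over $[s',s'']$ without meeting $c$. Then $c_j$ would meet it, a contradiction.

Now let $T^i(c_2)=r$ at the slope $s$. For nearby slopes $T^i$ is affine on a neighborhood of $c_2$ of fixed size. Since the kneading sequence is strictly monotone, $T^i(c_2)-r$ has opposite signs on the two sides of $s$. Let $g$ be the inverse of $T|_{[c,c_1]}$. Choose the parity of $l$ so that this affine map points from $g^l(y)$ towards $g^l(e)$. As $l\to\infty$, both points tend to $r$. By the intermediate value theorem, for large $l$ there is a slope near $s$ with $T^i(c_2)=g^l(y)$. Take $n=i+l$, and take $z$ near $c_2$ with $T^i(z)=g^l(e)$.
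\end{proof}

A \emph{scheme} consists of a settled slope and finitely many closed \emph{primary intervals} in $(c_2,c)\setminus\Gamma^+$. They are of two kinds.
\begin{itemize}
\item A \emph{hole} has regular non-tame endpoints with eventually periodic itineraries. There is at least one hole.
\item A \emph{primary box} has tame endpoints and a strictly monotone map $\zeta$ of $Z$ into its interior. On each of finitely many clopen intervals covering $Z$, the map $\zeta$ prefixes a fixed word to the itinerary.
\end{itemize}
A \emph{box} of order $n\ge0$ is an interval $D$ that $T^n$ maps homeomorphically onto a primary box. It inherits a map $\zeta_D$, whose image is its \emph{skeleton}. The \emph{frame} of a box consists of its endpoints and its skeleton. The frame of a hole consists of its endpoints. We require:
\begin{itemize}
\item[(S1)] If a box $D$ contains a frame point of a primary interval $V$, then either $D$ is $V$ and has order $0$, or $V$ lies in $D$ and misses the frame of $D$.
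\item[(S2)] The orbit of $c$ meets no hole. Neither does the orbit of a frame point of a primary interval, except that a hole contains its own endpoints at time $0$.
\end{itemize}
The frames of the primary intervals lie in some $\Gamma_m$. A box meeting $\Gamma_m$ has order less than $m$, so there are only finitely many such boxes. Hence the requirements on frames survive small changes of the slope.

A point is \emph{alive} if its orbit meets no hole. Let $\Lambda$ be the compact set of points whose orbits miss the interiors of the holes. A tame point of $\Lambda$ is alive, and so are all nearby points of a set $\Gamma_m$ containing it.

\begin{lemma}\label{boxes}
\begin{enumerate}
\item If two distinct boxes meet, then one lies in the other and misses its frame.
\item If a box meets $\Lambda$, then its frame is alive.
\item $\Lambda$ is nowhere dense, and the alive tame points are dense in it.
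\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $n$ be the smaller order. Both boxes lie in one lap of $T^n$, so we may assume that one of them is primary. If the other meets its frame, use (S1). If not, the other lies inside it.

(2) Suppose that $T^j$ maps a frame point of $D$ into a hole $H$. By (S2), $j$ is less than the order of $D$, so $T^j(D)$ is a box whose frame meets $H$. By (S1) it contains no endpoint of $H$. So it lies in the interior of $H$, and $D$ misses $\Lambda$.

(3) Let $U$ be a closed interval about a point of $\Lambda$. There is a first $j$ for which $T^j(U)$ meets a hole, since some image of $U$ is $I$. This already shows that $\Lambda$ has empty interior. The interval $T^j(U)$ is not contained in the interior of the hole, so some $x\in U$ is mapped to an endpoint of it. The orbit of $x$ meets no hole at any other time. Hence there are alive tame points arbitrarily near $x$, on one side of it.
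\end{proof}

A partition $P$ by tame points is \emph{good} if
\begin{itemize}
\item[(G1)] every box that meets both $\Lambda$ and $P$ has its endpoints in $P$, and
\item[(G2)] every point of $P\setminus\Lambda$ is an endpoint of a link that misses $\Lambda$.
\end{itemize}
Every finite set of tame points is contained in a good partition. First add a nearby point for each point outside $\Lambda$. Then add the endpoints of the boxes meeting both $\Lambda$ and the set. By Lemma \ref{boxes} these endpoints are alive and lie in no further boxes.

We regard a good partition as a pattern. A link is marked if it meets $\Lambda$. The blocks are the boxes that meet both $\Lambda$ and $P$. The link $\beta_D(\tau)$ is the one containing $\zeta_D(\tau)$, and $\eps_D$ is the orientation of $\zeta_D$. Lemma \ref{boxes} gives (P1) and (P2). By (G2), a cut is marked exactly when its point is alive. An unmarked link is covered by finitely many preimages of interiors of holes, so the pattern is unchanged by a small change of slope.

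Call a point of $\Gamma_m$ \emph{clear} for $P$ if it is alive and every box containing it meets $P$. The clear points form an open subset of $\Gamma_m$. Alive points of $P$ are clear, and so are the skeleton points of blocks, by Lemma \ref{boxes}. Every marked link has a clear tame point in its interior. To see this, take an alive tame point in its interior. If that point is not clear, take the largest box containing it that misses $P$, and then a tame point just outside that box.

\begin{lemma}\label{bonding}
If $P$ and $P'\supseteq T^{-n}(P)$ are good and $n\ge1$, then $[T^n]:P'\to P$ is a morphism.
\end{lemma}

\begin{proof}
Condition (M1) holds because $\Lambda$ is invariant and contains the critical orbit. A crossing of a block is a box, and (M2) follows. For (M3) take the links that meet $g^n(I)$, where $g$ is the inverse of $T|_{[c,c_1]}$. There is no primary interval in $[c,c_1]$. So if $x$ is clear, then $g^n(x)$ is alive, and every box containing $g^n(x)$ has order at least $n$ and is a crossing of a block of $P$. Thus the links containing $g^n(x)$ are usable. Apply this to a clear point in each marked link and to the alive points of $P$.
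\end{proof}

The next lemma is the main step.

\begin{lemma}\label{realize}
Suppose we are given a scheme, finitely many good partitions, and a morphism $\varphi:L\to P$ into one of them. Then we can change the slope by an arbitrarily small amount and add primary intervals, so that the given partitions remain good and keep their patterns, and the following holds for some arbitrarily large $n$. For every good partition $P'$ containing a certain finite set of tame points, there is a morphism $\psi:P'\to L$ with $\varphi\psi=[T^n]$.
\end{lemma}

\begin{proof}
In each marked link $v$ of each given partition fix a clear tame interior point $q_v$. Fix $m$ so that $\Gamma_m$ contains these points, the given partitions, the skeletons of their blocks, and the frames of the primary intervals.

\emph{Step 1: the partition $\tilde P$.} Let $L'$ be a section. We may assume that $\varphi$ is nondecreasing on it and, after shortening it, that its end links are usable. For each block $B$ of $P$, the crossing $J$ of $B$ in $L'$ is a block, by (M2). Its skeleton links are usable. Indeed, a block containing one of them contains all of $J$, and the first link of $J$ is usable by (P1) and the definition of a section.

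Among the links of $L'$ over a marked link $v$, select the following: the first one if the left endpoint of $v$ is alive; the last one if the right endpoint is alive; all skeleton links of the crossings $J$; and any one usable link if nothing else has been selected. All selected links are usable.

Recall that $\Lambda$ is nowhere dense, and that an endpoint of $v$ that is not alive lies outside $\Lambda$. We can therefore realize $L'$ as a partition $\tilde P\supseteq P$ by tame points in which only selected links meet $\Lambda$, and in which $\zeta_B(\tau)$ is interior to $\beta_J(\tau)$ for all $B$ and $\tau$. We also arrange that the points $q_v$ of the two end links of $P$ are interior to the end links of $\tilde P$. These properties survive small changes of the slope.

\emph{Step 2: the interval $A$.} By finitely many small changes of the slope, each giving a scheme, we find a pair $(A,n)$ imitating $\varphi$, with $A=[c_2,z]$ and $z$ tame, such that:
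\begin{itemize}
\item[(A1)] Each segment over a marked link $v$ has a preimage of $q_v$ in its interior.
\item[(A2)] For $0\le j<n$, the interval $T^j(A)$ misses the holes and the frames of the primary boxes.
\item[(A3)] $A$ lies to the left of $c$ and misses $\Gamma_m\cup\Gamma^+$. The orbits of $c_2$ and of the points of $A\cap T^{-n}(\Gamma_m)$ never return to $A$.
\end{itemize}
Begin with Lemma \ref{steer}, taking $e$ just to the left of the point $q_v$ of the first link of $P$, and $y$ alive and just to the right of the point $q_v$ of the last link. Then use the same lemma to carry out the unfolding steps that produce $w^\sharp$. There is at least one such step.

Each step ends in a segment over a marked link $v$, because the turns and the last letter of $w^\sharp$ are marked. In that segment choose $y$ alive and settled, close to a preimage of $q_v$ and farther from $c_2$ than that preimage. This preserves (A1). The early images of the new interval are close to the previous critical orbit, or lie in $[c,c_1]$, or equal the short interval $[\hat y,\hat z]$. Its later images lie in images of the previous interval. This preserves (A2), and shows that the new critical orbit is alive.

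For (A3), let $n'$ be the exponent before the last step. In the last step make $A$ so short that it misses $\Gamma^+$, the invariant set $\Gamma_{m+n'}$, and the orbit of $y$. Make it also miss $T^j(A)$ for $0<j<n-n'$, which is possible because $c_2$ is not periodic. Then (A3) holds.

Every box that meets $A$ has order at least $n$. Suppose instead that its order is $j<n$. By (A2), $T^j(A)$ lies in the interior of the corresponding primary box. The lap of $T^j$ containing our box has its left endpoint in $A$, so the image of this lap cannot contain the primary box. This is a contradiction.

Call $x\in A$ \emph{clear} if $T^n(x)$ is a clear point of $\Gamma_m$ for $P$. Such a point is alive, and every box containing it is mapped homeomorphically by $T^n$ onto a block of $P$. Such boxes lie in $A$ and correspond to crossings made by the tour.

\emph{Step 3: the new primary intervals.} Subdivide $A$ according to the tour, using tame points that are clear whenever they are interior to a segment over a marked link. Let $J_u$, $u\in L$, be the intervals of the descending part of the tour, including $\ell$. They are ordered from left to right as in $L$. Write $|B|=\bigcup_{u\in B}J_u$. For each marked $u$ choose a closed interval $I_u$ in the interior of $J_u$. Its endpoints are to be clear, regular and non-tame, with eventually periodic itineraries, and its interior is to contain a clear tame point. We make these choices so that the following hold.
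\begin{itemize}
\item Let the block $B$ of $L$ be a crossing of a block of $P$, so that $|B|$ is already a box. Then $\zeta_{|B|}(\tau)$ is interior to $I_{\beta_B(\tau)}$ for all $\tau\in Z$.
\item Let $B$ be any other block of $L$, and let $u$ be in its skeleton. Then the interior of $I_u$ contains a copy of $\beta_B^{-1}(u)$ that has orientation $\eps_B$ and consists of clear points.
\end{itemize}
There is room for all of this. In a segment that meets a skeleton of the first kind, the skeleton points are clear and regular. So there are open sets of clear points before, between and after the pieces of that skeleton. In any other segment over a marked link we use the clear points near the preimage of $q_v$. In the first segment we also choose, near that preimage, a point $z^*$ of the same kind as the endpoints of the $I_u$, so that $[z^*,z]$ lies within the interval of the first term of the tour.

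For each block $B$ of the second kind, declare $|B|$ to be a primary box, with the skeleton just chosen. Whenever $u<u'$ are consecutive marked links of $L$ that are not adjacent, declare the closed interval between $I_u$ and $I_{u'}$ to be a hole. Declare the closed interval between $I_\ell$ and $z^*$ to be a hole as well. All new frame points are clear. For the endpoints of $|B|$ this follows from (P1), since a cut of $P$ lying under a marked cut of $L$ is marked.

\emph{Step 4: this is a scheme.} By (A3), orbits in $\Gamma_m$ never meet the new primary intervals. Hence (S1) and (S2) still hold for the old frames, and the given partitions remain good and keep their patterns. Also by (A3), neither $c_2$ nor a clear point returns to $A$. The new holes are disjoint from one another, from $c_2$, and from the frames of the new boxes. This gives (S2).

Let $x$ be a clear point that either lies in some $I_u$ or is the subdivision point of a marked cut of $L$. We claim that the only boxes containing $x$ are of the form $|B|$, with $B$ a block of $L$. A new box of positive order cannot contain $x$, by (A3). An old box containing $x$ corresponds to a crossing made by the tour. The tour turns at $\ell$, so this crossing lies in the descending part. It contains a marked link, so it is a block by (M2). This proves the claim. In the same way no box contains $z^*$, which lies over an end link of $P$.

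Condition (S1) for a new box now follows from (P1) and (P2) in $L$. For the hole between $I_u$ and $I_{u'}$, note that no cut between $u$ and $u'$ is marked, so none of them bounds a block. A box $|B|$ containing an endpoint of this hole therefore contains the whole hole in its interior, and its skeleton misses the hole. The endpoints of the last hole lie in no box.

\emph{Step 5: the morphism.} Let $P'$ be good and contain $T^{-n}(\tilde P)$, the point $z$, the subdivision points, and a clear tame point interior to each $I_u$. Define $\psi$ by Lemma \ref{retract}.

A marked link of $P'$ has an alive point in its interior. If that point is in $A$, it lies in some $J_u$ with $u$ marked, or in $[z^*,z]$. If not, $T^n$ maps it into a selected link of $\tilde P$. The critical orbit is alive, so it too lies in selected links. This proves (M1).

The links of $P'$ in $\bigcup_uJ_u$ form a section. Indeed, by the claim in Step 4, the links adjacent to the chosen clear points and to the points of the marked cuts of $L$ are usable.

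For (M2), let $J$ be a crossing of a block $B$ of $L$, and suppose that $J$ contains a marked link. If $J$ lies to the left of $J_\ell$, then it is the box $|B|$, and (M2) holds by Step 3. Otherwise $J$ lies to the right of $J_\ell$. There $\psi$ takes no value below the first link of $L'$. So that link is not in $B$, and $J$ lies on one side of $[z^*,z]$. It cannot lie in $A$, since it would then be inside a hole. Hence $B$ lies in $L'$ and contains a selected link. That link is usable, so $B$ is a crossing of a block of $P$. Then $J$ is a crossing of the same block under $[T^n]$, and it is a block by Lemma \ref{bonding}. By Step 1, $\psi\beta_J=\beta_B$, and the signs agree as required.
\end{proof}

\begin{lemma}\label{limit}
There is a slope $s(Z)\in S$ such that $X_{s(Z)}$ has a generic presentation $(P_i,n_i)$ in $\C C(Z)$ with the following properties.
\begin{enumerate}
\item The pattern $P_0$ has no blocks and does not depend on $Z$.
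\item For each $i$, the critical orbit lies in the marked links of $P_i$.
\item Each block $B$ of $P_i$ has a strictly monotone continuous map $\zeta_B:Z\to|B|$, with $\zeta_B(\tau)$ interior to $\beta_B(\tau)$. If the block $J$ of $P_j$ is a crossing of $B$, then $T^{n_j-n_i}\zeta_J=\zeta_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a settled slope interior to $S$ and a tame point in $(c_2,c)\setminus\Gamma^+$. A sufficiently small hole about that point, with endpoints in the same $\Gamma_m$, gives a scheme. Let $P_0$ be a good partition and $n_0=0$.

Suppose that at stage $j$ we have a scheme with slope $s_j$, and good partitions $P_0,\dots,P_j$. Choose a closed interval $S_j$ with rational endpoints and length less than $2^{-j}$, containing $s_j$ in its interior and contained in the previous interval. Make it so small that the partitions, the skeletons of their blocks, the maps between the partitions and property (3) continue over all of $S_j$. For $j\ge1$ we also require that the links of $P_j$ have length less than $2^{-n_j}/j$ throughout $S_j$.

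Apply Lemma \ref{realize} to a morphism $\varphi:L\to P_i$ with $i\le j$. Take the new slope interior to $S_j$ and $n_{j+1}=n_i+n>n_j$. Take a sufficiently fine good partition $P_{j+1}$ containing $T^{n_j-n_{j+1}}(P_j)$ and the finite set given by that lemma. The bonding maps are morphisms by Lemma \ref{bonding}. By Lemma \ref{category} we can arrange that every morphism into every $P_i$ is treated at some stage.

Let $s(Z)$ be the common point of the $S_j$. The bound on the links gives $\delta_j\to0$, so we have a generic presentation. Property (2) holds at all slopes $s_j$ with $j\ge i$, and it passes to the limit.
\end{proof}

\section{Recovering the Order}

Let $X=X_{s(Z)}$, with the presentation of Lemma \ref{limit}. We show that the topology of $X$ determines the order type of $Z$ up to reversal.

\begin{lemma}\label{marked}
The folding points of $X$ are the points determined by threads of marked links.
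\end{lemma}

\begin{proof}
If $\ba x\in F$, then by \eqref{raines} and Lemma \ref{limit}(2) each $x_{n_i}$ lies in a marked link. These links form an inverse system of nonempty finite sets, which has a thread.

Conversely, every marked link $v$ of $P_i$ contains some $c_k$. This is clear for the last link $b$. Any other $v$ is a turn of the test morphism with $N=\{v,b\}$. By genericity and (M3) it is then a turn of some $\rho_{ij}$. So if $\ba x$ comes from a marked thread, then for each $j>i$ the point $x_{n_j}$ shares a link with some $c_k$. Applying $T^{n_j-n_i}$ and letting $j\to\infty$ gives $x_{n_i}\in\w(c)$.
\end{proof}

A \emph{bar} is an arc $D\subset X$ such that, for all large $j$, $\pi_{n_j}$ maps $D$ homeomorphically onto $|B_j|$ for some block $B_j$ of $P_j$. Each $B_{j+1}$ is then a crossing of $B_j$. By Lemma \ref{limit}(3), the maps $\zeta_{B_j}$ define a monotone embedding of $Z$ in the interior of $D$. Its image $Z_D$ consists of folding points. The \emph{frame} of $D$ is $Z_D$ together with the two ends of $D$. By (P1) and (P2), if two distinct bars meet, then one lies in the other and misses its frame.

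\begin{lemma}\label{lift}
Let $J$ be an interval of $P_j$ containing neither end link. There is an arc that $\pi_{n_j}$ maps homeomorphically onto $|J|$, which has a folding point over every marked link of $J$ and a bar over every block in $J$.
\end{lemma}

\begin{proof}
Put $J_j=J$, and let $J_{k+1}$ be the crossing of $J_k$ in a section of $\rho_{k,k+1}$. The inverse limit of the intervals $|J_k|$ is an arc. Over every marked link of $J_k$ there is a marked link of $J_{k+1}$. Now use Lemma \ref{marked} and (M2).
\end{proof}

An \emph{inner arc} is an embedding $\gamma:[0,1]\to X$ that extends to an embedding of $[-1,2]$. We write $\gamma_j=\pi_{n_j}\gamma$.

\begin{lemma}\label{inner}
If $\gamma$ is an inner arc, then $\gamma_j$ is injective for all large $j$.
\end{lemma}

\begin{proof}
For large $n$, the fibers of $\pi_n\gamma$ in $[-1,2]$ have diameter less than $1$. Choose an open interval $V\supset\pi_n\gamma[0,1]$ that misses the values at $-1$ and $2$. Let $(t_-,t_+)$ be the component of its preimage that contains $[0,1]$. Then $t_-$ and $t_+$ are mapped to different endpoints of $V$. For $k\ge n$, the path $\pi_k\gamma$ on $(t_-,t_+)$ stays strictly between $\pi_k\gamma(t_-)$ and $\pi_k\gamma(t_+)$. By Lemma \ref{zigzag}, $T^{k-n}$ is injective on its image. So two points of $\gamma[0,1]$ with the same $n$th coordinate agree in all coordinates.
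\end{proof}

Let $\gamma$ be an inner arc, and let $p,q\in(0,1)$ with $\gamma(p),\gamma(q)\in F$. We say that $p$ \emph{forces} $q$ if the following holds. Whenever paths $\gamma^k$ in $X$ converge uniformly to $\gamma$, and $p_k\to p$ with $\gamma^k(p_k)\in F$, there are $q_k\to q$ with $\gamma^k(q_k)\in F$. A set $W\subseteq F$ is \emph{tied} if there is an inner arc $\gamma$ with $W\subset\gamma(0,1)$ such that any two points of $\gamma^{-1}(W)$ force each other. Homeomorphisms preserve tied sets.

\begin{lemma}\label{tied}
If a bar $D$ lies in $\gamma(0,1)$ for an inner arc $\gamma$, then $Z_D$ is tied. There is such a bar.
\end{lemma}

\begin{proof}
Let $\gamma(p),\gamma(q)\in Z_D$, and let $\gamma^k$ and $p_k$ be as in the definition. Fix $j$ so that $\gamma_j$ is injective and $D$ lies over a block $B$ of $P_j$. For large $k$, the path $\pi_{n_j}\gamma^k$ passes from one end of $|B|$ to the other, through its interior, during a time interval that has $p_k$ in its interior. At each later level this part of $\gamma^k$ projects onto a crossing of $B$. The crossing contains a marked link, since $\gamma^k(p_k)\in F$, and so it is a block. Hence this part of $\gamma^k$ traces a bar. That bar has a skeleton point $\gamma^k(q_k)\in F$ with $\pi_{n_j}\gamma^k(q_k)=\gamma_j(q)$. Since $\gamma_j$ is injective, $q_k\to q$.

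For existence, let $L$ be obtained from $P_0$ by replacing the last link with five marked links, the middle one being a block. The natural map $L\to P_0$ is a morphism, so there is a morphism $P_j\to L$. Apply Lemma \ref{lift} to the crossing of the middle three links in its section.
\end{proof}

\begin{lemma}\label{frame}
Every infinite tied set lies in the frame of a bar as in Lemma \ref{tied}.
\end{lemma}

\begin{proof}
Let $W$ be tied by means of $\gamma$, extended to $[-1,2]$. In this proof we only consider bars contained in $\gamma(-\frac12,\frac32)$. For $\ba x\in W$, let $\Phi(\ba x)$ be the closure of the union of $\{\ba x\}$ and the frames of the bars containing $\ba x$. We first show that
\begin{equation}\label{phi}
W\subseteq\Phi(\ba x)\quad\text{for all }\ba x\in W.
\end{equation}

Let $\ba x=\gamma(p)$, and let $(v_j)$ be a marked thread determining $\ba x$. Take $i$ so large that $\gamma_i$ is injective on $[-\frac12,\frac32]$. Let $E$ be the interval of links of $P_i$ that meet $\gamma_i[0,1]$. For large $i$, $|E|$ lies in $\gamma_i(-\frac12,\frac32)$, and $v_i\subset\gamma_i(0,1)$. Let $a$ and $b$ be the nearest marked links below and above $E$. By (P1), a block strictly between $a$ and $b$ lies in $E$.

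Let $N$ consist of $a$, $b$, $v_i$, and the skeletons and bounding cuts of all blocks $B$ with $v_i\in B\subseteq E$. The part of $\gamma$ over such a block is a bar containing $\ba x$, because at each later level $j$ it projects onto a crossing containing $v_j$. So every link of $N\cap E$ meets $\pi_{n_i}\Phi(\ba x)$. By (P1) and (P2), a block in $E$ that meets $N$ contains $v_i$. Hence $N$ defines a test morphism $L\to P_i$, and genericity gives a morphism $\psi:P_j\to L$.

Let $J$ be the crossing, in a section of $\psi$, of the copy of $E$ in the third run of $L$. All marked links of $J$ lie over $N$, and one of them lies over $v_i$. In the arc that Lemma \ref{lift} gives for $J$, take the path $\gamma^i$ with $\pi_{n_i}\gamma^i=\gamma_i$. It is within $\delta_i$ of $\gamma$, and it passes through a folding point at a time $p_i$ with $\gamma_i(p_i)\in v_i$. If $\gamma^i(t)\in F$, then $\gamma_i(t)$ lies in a link of $N\cap E$, so $\gamma(t)$ is within $\delta_i$ of $\Phi(\ba x)$. Letting $i\to\infty$, we see that $p$ can force $q$ only if $\gamma(q)\in\Phi(\ba x)$. This proves \eqref{phi}.

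Next, a bar $D$ with a point of $W$ in its interior contains $W$. For suppose that $\ba y\in W\setminus D$. A bar containing $\ba y$ is either disjoint from $D$, or contains $D$ and has its frame outside $D$. So $\Phi(\ba y)$ misses the interior of $D$, contrary to \eqref{phi}.

Now take four points $\ba x^1<\ba x^2<\ba x^3<\ba x^4$ of $W$, ordered along $\gamma$. By \eqref{phi}, there are bars containing $\ba x^1$ with frame points between $\ba x^2$ and $\ba x^4$ and arbitrarily close to $\ba x^3$. Each such bar has $\ba x^2$ in its interior, so it contains $W$. There cannot be two of them, since the smaller would contain a frame point of the larger. So there is just one, say $D$, and $\ba x^3$ lies in its frame. Every other bar containing $\ba x^3$ has its frame outside $D$. Since $W\subseteq D\cap\Phi(\ba x^3)$, the set $W$ lies in the frame of $D$.
\end{proof}

\begin{lemma}\label{recover}
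If $Z$ and $Z'$ are order isomorphic, then $X_{s(Z)}$ and $X_{s(Z')}$ are homeomorphic. Conversely, if these spaces are homeomorphic, then $Z$ is order isomorphic to $Z'$ or to its reverse.
\end{lemma}

\begin{proof}
The first statement follows from Lemmas \ref{unique}, \ref{category} and \ref{limit}. For the second, let $h$ be a homeomorphism and let $D$ be a bar as in Lemma \ref{tied}. By Lemma \ref{frame}, $h(Z_D)$ lies in the frame of a bar $D'$ of the same kind. The cores contain no simple closed curve, so $h$ is monotone on $Z_D$ with respect to the orders of $D$ and $D'$. The ends of $D'$ are isolated extreme points of its frame, while the extreme points of $Z$ are not isolated. Hence $h(Z_D)\subseteq Z_{D'}$.

In the same way, $h^{-1}(Z_{D'})\subseteq Z_{D''}$ for some bar $D''$. Then $Z_D\subseteq Z_{D''}$, which forces $D=D''$. Thus $h(Z_D)=Z_{D'}$.
\end{proof}

\begin{theorem}\label{partB}
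Part (B) of the Main Theorem holds.
\end{theorem}

\begin{proof}
By a theorem of Friedman and Stanley \cite{FS}, isomorphism of countable graphs is Borel reducible to isomorphism of linear orders on $\N$. So it is enough to treat such an order $\Theta$. Let $\eta$ be the order type of the rationals, and realize
$$\Theta^+=\eta+3+\eta+\sum_{\theta\in\Theta}(2+\eta)$$
on $\N$ in a Borel way. Among the maximal finite intervals of $\Theta^+$ there is exactly one of size three. Those of size two lie to its right and are ordered like $\Theta$. So if $\Theta_1^+$ is isomorphic to $\Theta_2^+$ or to its reverse, then $\Theta_1\cong\Theta_2$.

The numbers $\sum_{n\in U}3^{-n}$, where $U$ runs through the initial segments of $\Theta^+$, form a compact subset of a fixed Cantor set. Carry it into $\Gamma^*$ by a fixed order isomorphism, and call the result $Z_\Theta$. It is ordered like the set of initial segments. Its extreme points are not isolated, and its jumps are ordered like $\Theta^+$. By Lemma \ref{recover}, the cores with slopes $s(Z_{\Theta_1})$ and $s(Z_{\Theta_2})$ are homeomorphic if and only if $\Theta_1\cong\Theta_2$.

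It remains to make $\Theta\mapsto s(Z_\Theta)$ Borel. Each stage in the proof of Lemma \ref{limit} is described by finitely many data: eventually periodic itineraries, finite words, natural numbers naming jumps of $Z_\Theta$, rational numbers, and maps between finite chains. These data range over a countable set that does not depend on $\Theta$, and the same is true of the morphisms to be treated. The requirements on the data are countably many statements about the relative position of points and compact sets with given itineraries, at one slope or over a compact interval of slopes. Each of them is a Borel condition on $\Theta$. At every stage take the first data that meet the requirements. Then each $S_j$ is a Borel function of $\Theta$, and so is their common point.
\end{proof}

Theorems \ref{partA} and \ref{partB} make up the Main Theorem. Homeomorphism of compact metric spaces is an analytic relation, and isomorphism of countable graphs is complete analytic \cite{FS}. So we also have the following.

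\begin{corollary}
Let $S\subseteq(\sqrt2,2]$ be a nondegenerate interval. The set of pairs $(s,t)\in S^2$ for which $X_s$ and $X_t$ are homeomorphic is complete analytic. In particular, no Borel real-valued function of the slope is a complete invariant of the cores over $S$, and the Core Ingram Conjecture fails in $S$.
\end{corollary}

\end{document}
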